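\documentclass[11pt]{amsart}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage{amssymb,amsthm,mathtools,enumerate}
\usepackage[linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introA}{Theorem \ref{thm:main}}
\newtheorem*{introB}{Theorem \ref{thm:untwisted}}
\newtheorem*{introC}{Theorem \ref{thm:spine}}
\newtheorem*{introD}{Corollary \ref{cor:finite}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\Gamma}
\newcommand{\AG}{A_\G}
\newcommand{\OG}{\mathcal O_\G}
\newcommand{\TG}{\mathcal T_\G}
\newcommand{\Sa}{\mathbb S}
\newcommand{\US}{\widetilde{\mathbb S}}
\newcommand{\WP}{\mathcal P}
\newcommand{\C}{\mathcal C}
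\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\hG}{\widehat G}
\newcommand{\p}{\mathfrak p}
\newcommand{\bb}{\mathfrak b}
\newcommand{\hh}{\mathfrak h}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\dlk}{dlk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\tr}{tr}

\title[Fixed sets in outer space for RAAGs]{Outer space for RAAGs is a classifying space for proper actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\AG$ be a right-angled Artin group and $\OG$ the outer space of Bregman--Charney--Vogtmann. We prove that the fixed set in $\OG$ of every finite subgroup of $\Out(\AG)$ is nonempty and contractible, and that the same holds for finite subgroups of the untwisted group $U(\AG)$ acting on the spine $K_\G$. We also construct an equivariant deformation retract of $\OG$ with compact quotient. It follows that $\Out(\AG)$ has finitely many conjugacy classes of finite subgroups.
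\end{abstract}

\maketitle

\section{Introduction}

The outer automorphism group of a right-angled Artin group (RAAG) $\AG$ is $\GL(n,\Z)$ when the defining graph $\G$ is complete, and $\Out(F_n)$ when $\G$ is discrete. In both cases the finite subgroups can be studied through an action on a contractible space. A finite subgroup of $\GL(n,\Z)$ fixes a nonempty convex subset of the symmetric space. A finite subgroup of $\Out(F_n)$ fixes a point of Outer space \cite{Cul,Khr,Zim}, and its fixed set is contractible \cite{KV,Whi}. Thus both spaces are \emph{classifying spaces for proper actions}.

For general $\G$, Charney, Stambaugh and Vogtmann \cite{CSV} built a contractible complex $K_\G$ on which the untwisted subgroup $U(\AG)\le\Out(\AG)$ acts properly and cocompactly. Its vertices are marked cube complexes called \emph{$\G$-complexes}. By skewing the cubes, Bregman, Charney and Vogtmann \cite{BCV} obtained a contractible space $\OG$ on which all of $\Out(\AG)$ acts, and they asked whether it is a classifying space for proper actions. In \cite{BCV2} they proved that every finite subgroup of $U^0(\AG)$ fixes a point of $K_\G$, where $U^0(\AG)\le U(\AG)$ is generated by inversions, folds and partial conjugations. They conjectured that these fixed sets are contractible, and left open the case of subgroups involving graph automorphisms or twists. Hensel--Kielak \cite{HK} and Fioravanti \cite{Fio} had earlier realized finite groups of untwisted automorphisms on nonpositively curved cube complexes, which need not be $\G$-complexes.

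We answer the question of \cite{BCV}, with no restriction on the graph or the subgroup.

\begin{introA}
For every finite subgroup $G<\Out(\AG)$, the fixed set $\OG^G$ is nonempty and contractible. The action of $\Out(\AG)$ on $\OG$ is proper, and $\OG$ is equivariantly homotopy equivalent to a simplicial model for $\underline E\Out(\AG)$.
\end{introA}

Along the way we prove the conjecture of \cite{BCV2}, for the larger group $U(\AG)$.

\begin{introB}
For every finite subgroup $G<U(\AG)$, the fixed set $K_\G^G$ is nonempty and contractible. Thus $K_\G$ is a cocompact model for $\underline EU(\AG)$.
\end{introB}

The action on $\OG$ is not cocompact, so a fixed point theorem alone does not bound the number of finite subgroups up to conjugacy. The following result fills this gap.

\begin{introC}
The space $\OG$ has an $\Out(\AG)$-equivariant deformation retract with compact quotient.
\end{introC}

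\begin{introD}
The group $\Out(\AG)$ has finitely many conjugacy classes of finite subgroups.
\end{introD}

We do not claim that the retract has the smallest possible dimension.

\subsection{Structure of the paper and outline of the proof}
Section~\ref{sec:review} collects what we need from \cite{CSV} and \cite{BCV}. Instead of gluing complexes for invariant subgraphs, as in \cite{BCV2,HK}, we describe a complex by functions on $\AG$ which we call \emph{cuts}. A cut records either a hyperplane or a linear coordinate in a direction that can be twisted. Compatible families of cuts form a poset, defined in Section~\ref{sec:cuts}, on which twists and graph automorphisms act as naturally as the other automorphisms. (A different intrinsic description of $K_\G$, by hyperplane collapses, is due to Abgrall \cite{Abg}.)

In Section~\ref{sec:thin} we find a fixed point in this poset by minimizing a norm. The method adapts the thin cuts of Dicks and Dunwoody \cite{DD} to cuts with varying infinite stabilizers. In Section~\ref{sec:surgery} we contract the fixed set by surgery. This is modeled on Hatcher's surgery of sphere systems \cite{Hat}, which was applied to fixed sets in \cite{HOP}. The crossings we remove resemble the weak crossings of Scott--Swarup \cite{SS} and those removed by the panel collapse of Hagen--Touikan \cite{HT}.

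Section~\ref{sec:K} identifies the untwisted poset with $K_\G$. Section~\ref{sec:O} parametrizes $\OG$ by weighted families of cuts, and Section~\ref{sec:main} proves the results about $\OG$.

\section{Review of RAAGs and their outer spaces}\label{sec:review}

\subsection{RAAGs}
Write $A=\AG$ and let $V$ be the vertex set of $\G$. We assume $|V|\ge2$, since the case $A=\Z$ is trivial. Write $u\le v$ if $\lk(u)\subseteq\st(v)$, write $u\le_tv$ if $\st(u)\subseteq\st(v)$, and write $u<_tv$ if the last inclusion is strict. A vertex $v$ is \emph{twist-dominant} if $u\le_tv$ for some $u\ne v$, and \emph{twist-minimal} otherwise. If $v$ is twist-dominant, then $\dlk(v)=\lk(\lk(v))$ consists of $v$ alone \cite[Lemma 2.1]{BCV}. The group $\Out(A)$ is generated by graph automorphisms, inversions, partial conjugations and transvections $u\mapsto uv$ with $u\le v$ \cite{Lau,Ser}. A transvection is a \emph{twist} if $u$ and $v$ are adjacent. The other generators generate $U(A)$.

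A \emph{parabolic} subgroup is a conjugate of a special subgroup $A_\Delta$, and a \emph{basic element} is a conjugate of a vertex. We use the following standard facts (see \cite{AM,Ser}). Parabolic subgroups are closed under taking roots, their intersections are parabolic, and conjugate ones cannot be properly nested. The normalizer $N(A_\Delta)$ is $A_\Delta\times A_{\lk(\Delta)}$, and the centralizer $C(A_\Delta)$ is generated by the vertices commuting with $A_\Delta$. A basic element of $A$ lying in $A_\Delta$ is conjugate in $A_\Delta$ to a vertex of $\Delta$.

We identify $A$ with the vertex set of the universal cover $\US$ of the Salvetti complex $\Sa$. The hyperplane dual to the edge from $x$ to $xu$ crosses the convex subcomplex $yA_\Delta$ if and only if $xux\inv\in yA_\Delta y\inv$. Neighborhoods are always of finite radius, and a set is \emph{near} a subgroup if it lies in a neighborhood of it. A set near two subgroups is near their intersection. We freely use the Helly property of convex subcomplexes, and the fact that disjoint convex subcomplexes are separated by a hyperplane.

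\subsection{$\G$-complexes}
Let $L$ be the link of a vertex. A \emph{$\G$-partition} with link $L$ divides the letters $V^\pm\setminus L^\pm$ into two \emph{sides}, each with at least two letters. Commuting letters that are not mutually inverse must lie on the same side, and some vertex with link $L$, called a \emph{base}, must be separated from its inverse. Two partitions are \emph{compatible} if their bases are adjacent or they have disjoint sides.

A set $\Pi$ of pairwise compatible partitions determines a \emph{blowup} $\Sa^\Pi$. This is a special cube complex with one hyperplane for each element of $V\cup\Pi$, and two hyperplanes cross exactly when their bases are adjacent. (A vertex is its own base.) Collapsing the hyperplanes in $\Pi$ is a homotopy equivalence $\Sa^\Pi\to\Sa$. We need two further facts from \cite[Section 3]{CSV} and \cite[Section 3]{BCV}.
\begin{enumerate}[(B1)]
\item Suppose a hyperplane of the universal cover has base $v$, and an endpoint of a dual edge collapses to $x\in A$. Then the stabilizer of the hyperplane is $xA_{\lk(v)}x\inv$, and it acts cocompactly on the hyperplane.
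\item If $v$ is a base of $\WP$, then collapsing the hyperplane $v$ of $\Sa^{\{\WP\}}$ gives $\Sa$, with its marking changed by an element of $U(A)$.
\end{enumerate}
A \emph{$\G$-complex} is a cube complex isomorphic to a blowup. A marking is \emph{untwisted} if it differs from the collapse map by an element of $U(A)$. The complex $K_\G$ is the realization of the poset of $\G$-complexes with untwisted markings, ordered by hyperplane collapse.

\subsection{Skewed $\G$-complexes}
An \emph{allowable} structure $\F$ on a $\G$-complex makes each cube a Euclidean parallelotope, consistently on faces, subject to two conditions \cite[Section 5]{BCV}.
\begin{enumerate}[({A}1)]
\item Let $e_j$ be the edges at a corner of a maximal cube, with bases $u_j$, and let $K_i$ be the span of the $e_j$ with $u_i\le_tu_j$. If $u_i$ and $u_j$ are incomparable under $\le_t$, then the orthogonal complements of $K_i\cap K_j$ in $K_i$ and in $K_j$ are perpendicular.
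\item Edges based at the same twist-dominant vertex, oriented in its direction, make the same angle with the edges dual to any given hyperplane that crosses them.
\end{enumerate}
The resulting \emph{skewed $\G$-complex} is locally CAT(0). We do not normalize its volume. A point of $\OG$ is a skewed $\G$-complex with an arbitrary marking, up to marking-preserving isometry. The isometry need not preserve the cubes.

The space $\TG$ consists of skewed $\G$-complexes with untwisted markings, now up to isometries that do preserve the cubes. It has one cell for each vertex of $K_\G$, parametrized by lengths and angles. One passes to a face by letting the edges dual to the collapsed hyperplanes shrink to length zero \cite[Section 6]{BCV}. By \cite[Section 7]{BCV}, the forgetful map $\Theta\colon\TG\to\OG$ is a surjective fibration and $\OG$ is contractible. We use only the consequence that $\Theta$ is continuous and has a continuous section.

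\section{Cuts and systems}\label{sec:cuts}

\subsection{Domains}
We treat two settings at once.
\begin{itemize}
\item In the \emph{untwisted setting}, $\mathcal G=U(A)$ and $\Lambda_v=\lk(v)$ for all $v$. Here we assume that no vertex is central. This costs nothing, since deleting the central vertices does not change $K_\G$.
\item In the \emph{twisted setting}, $\mathcal G=\Out(A)$. We put $\Lambda_v=\st(v)$ if $v$ is twist-dominant and $\Lambda_v=\lk(v)$ otherwise.
\end{itemize}
Let $P_v=A_{\Lambda_v}$ and $[v]=\{w\mid\Lambda_w=\Lambda_v\}$. A \emph{domain} is a conjugate of some $P_v$. It is a \emph{link domain} or a \emph{star domain} according to the form of $\Lambda_v$. The domain of the basic element $xvx\inv$ is $xP_vx\inv$. In all cases
\[N(P_v)=A_{\lk(v)}\times A_{\dlk(v)}\qquad\text{and}\qquad C(P_v)=\langle w\mid w\ge v\rangle .\]
Automorphisms representing elements of $\mathcal G$ permute the domains of each kind. Indeed, if $y\notin\Lambda_v$ then $\Lambda_v\setminus\st(y)$ lies in one component of $\G\setminus\st(y)$, and a transvection $u\mapsto uy$ in $\mathcal G$ with $u\in\Lambda_v$ has $y\in\Lambda_v$.

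Distinct domains are \emph{orthogonal}, written $P\perp Q$, if their centralizers commute. We also declare each star domain orthogonal to itself.

\begin{lemma}\label{lem:orth}
Let $z$ be a basic element with domain $Q$. Then $P\perp Q$ if and only if $z\in P$.
\end{lemma}
\begin{proof}
Assume $P=P_v$. The case $Q=P$ is clear, so let $Q\neq P$. If $P\perp Q$, then $z$ commutes with $v$ and $z\ne v$, so $z\in A_{\lk(v)}\subseteq P$. Conversely, if $z\in P$ we may conjugate so that $z=u\in\lk(v)$. Let $u'\ge u$ and $v'\ge v$. Then $u'\in\st(v)$. If $u'\in\lk(v)$, it commutes with $v'$. If $u'=v$, then $v'\in\st(u)\subseteq\st(v)$, so again they commute.
\end{proof}

We say $Q$ is \emph{visible from} $P$ if $Q\not\perp P$ and $Q\not\subseteq P$. A star domain contains its basic elements, so it is visible from every domain not orthogonal to it. The domain $A$, which occurs when there is a central vertex, is orthogonal to all domains.

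\subsection{Functions}
Let $R$ be parabolic. An \emph{$R$-function} is a map $f\colon A\to\R$ with two properties. First, $f(px)=\chi_f(p)+f(x)$ for $p\in R$, where $\chi_f\colon R\to\R$ is a homomorphism, the \emph{character} of $f$. Second, the set $\delta f$ of edges on which $f$ is nonconstant is near $R$, or equivalently is a finite union of $R$-orbits. Since $f(y^np)=f(y^n)$ whenever $y^n$ is far from $R$,
\begin{equation}\label{eq:char}
\chi_f(p)=0\quad\text{if $p$ commutes with some $y\notin R$.}
\end{equation}
Two $R$-functions are \emph{equivalent} if they have the same character and their difference is constant outside a neighborhood of $R$. The group $A$ acts by $(gf)(x)=f(g\inv x)$, and $\Aut(A)$ acts by precomposition with the inverse. Up to equivalence, conjugation by $g$ acts as $g$ does.

Let $\Omega$ be the set of elements of $A$ lying in no proper domain of the twisted setting. We use this $\Aut(A)$-invariant set in both settings. If $R$ lies in a proper domain and $\omega\in\Omega$, then $\omega^n$ leaves every neighborhood of $R$. So $f(\omega^nx)$ is eventually constant, with a value independent of $x$. These \emph{boundary values} define a function on $\Omega$, which we also call $f$. Notation such as $\{f=a\}$ refers to subsets of $\Omega$ unless we say otherwise.

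\begin{lemma}\label{lem:dense}
Boundary values determine an $R$-function outside a neighborhood of $R$. Each halfspace of $\US$, and each intersection of two halfspaces bounded by crossing hyperplanes, contains all large powers of some $\omega\in\Omega$.
\end{lemma}
\begin{proof}
Given a reduced word $y$, let $g=\prod_{v\in V}v^{\pm1}$, where each sign is that of the last occurrence of $v$ in $y$, if there is one. Then $yg^n$ is reduced. The element $\omega=ygy\inv$ lies in $\Omega$, because all its exponent sums are nonzero. So a geodesic ray from $1$ through $y$ stays at bounded distance from the powers of $\omega$. After $y$ this ray never recrosses a hyperplane separating $1$ from $y$, and it never gets closer to a special subgroup. Both claims follow after translating.
\end{proof}

If $R\le B$ are parabolic, the \emph{transfer} $\tr_Bf=\sum_{pR\subseteq B}\big(pf-(pf)(1)\big)$ has finitely many nonzero terms at each point. It is a $B$-function with character
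\begin{equation}\label{eq:transfer}
g\longmapsto\sum_{Rx\subseteq B}\big(f(xg)-f(x)\big).
\end{equation}
Its boundary values, when defined, can be computed term by term.

\begin{lemma}\label{lem:transfer}
Let $f$ be a $P_v$-function and let $A_\Delta\supseteq N(P_v)$. The character of $\tr_{A_\Delta}f$ vanishes on $w\in\Delta$ unless $\lk(w)\subseteq\Lambda_v$. For $w\in[v]$ its value does not depend on $\Delta$.
\end{lemma}
\begin{proof}
Put $P=P_v$ and $g=w$, and group the terms of \eqref{eq:transfer} into $\langle w\rangle$-orbits of cosets. For $y\in\lk(w)$, the orbits of $Px$ and $Pxy$ in $P\backslash A$ have the same sum. If $xyx\inv\notin P$, then the orbits of the $Pxy^n$ are distinct. Only finitely many orbits have nonzero sum, so this common sum is zero.

Hence only those $x$ with $xA_{\lk(w)}x\inv\subseteq P$ contribute. This condition forces $\lk(w)\subseteq\Lambda_v$. For $w\in[v]$ it forces $x\in N(P)$. This is clear for a link domain. For a star domain, choose $u\le_tw$ with $u\ne w$. Then $xux\inv\in P$, so $x\in PA_{\st(u)}=P$.
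\end{proof}

For a domain $P$ and a $P$-function $f$, define the \emph{class} $\lambda(f)$ to be the restriction to $C(P)$ of the character of $\tr_{N(P)}f$. It is linear in $f$ and natural under automorphisms. It vanishes if $f$ is $P$-invariant and vanishes on $N(P)$ outside a neighborhood of $P$. For a star domain it is the restriction of $\chi_f$.

Let $E_P$ be the vector space of all classes. By Lemma~\ref{lem:transfer}, $\lambda(f)$ is determined by its values on $[v]$ when $P=P_v$. All integer values are realized by integer-valued functions. For a link domain, use indicator functions of halfspaces of $\US$. For a star domain, use exponent sums of the nearest point of $P$. Thus $E_{P_v}=\R^{[v]}$, with a natural lattice $\Z^{[v]}$.

\subsection{Systems}
\begin{definition}
A \emph{wall} is an equivalence class of $\{0,1\}$-valued $P$-functions $f$ with $\lambda(f)\ne0$, where $P$ is a link domain. We identify $f$ with $1-f$. A \emph{height} is an equivalence class of $P$-functions with $\lambda(f)\ne0$, where $P$ is a star domain. A \emph{cut} is a wall or a height.

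Cuts $f$ and $h$ are \emph{compatible} if their domains are orthogonal, or if
\[\Omega=\{f=a\}\cup\{h=b\}\quad\text{for some }a,b\in\R.\]
Otherwise they \emph{cross}. A \emph{system} is a set of pairwise compatible cuts, consisting of finitely many $A$-orbits, such that for each domain $P$ the classes of the cuts with domain $P$ span $E_P$. Let $\C$ be the poset of systems, ordered by inclusion.
\end{definition}

The group $\mathcal G$ acts on $\C$. For $A=F_n$, systems correspond to graphs in the spine of reduced Outer space. For $A=\Z^n$, they are the finite spanning sets of nonzero linear forms.

\subsection{Relative position}
\begin{lemma}\label{lem:position}
Let $f$ be a $P$-function and let $Q$ be visible from $P$.
\begin{enumerate}
\item There is a number $f(Q)$ such that, on any neighborhood of $N(Q)$, we have $f=f(Q)$ outside a neighborhood of $P$. If $Q'$ is also visible from $P$ and $N(Q)\cap N(Q')\not\subseteq P$, then $f(Q)=f(Q')$.
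\item Let $h$ be a cut with domain $Q$. On $\{f=f(Q)\}$, and on any finite intersection of such sets, $h$ takes both values if it is a wall, and is unbounded above and below if it is a height. In particular, $\Omega=\{f=a\}\cup\{h=b\}$ forces $a=f(Q)$.
\item If $q\in Q\setminus P$, then $\{f\ne f(Q)\}$ is disjoint from its translate by some positive power of $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Assume $Q=P_u$ and write $N(Q)=B_1\times B_2$ with $B_1=A_{\lk(u)}$. By Lemma~\ref{lem:orth}, $u\notin P$, so $B_2\not\subseteq P$. Also $B_1\not\subseteq P$. For a link domain $Q$ this is the hypothesis. For a star domain, $B_1$ contains a vertex $u'\le_tu$. If $u'\in P$, then the basic elements with domain $P$ lie in $P_{u'}\subseteq Q$, giving $P\perp Q$.

The parabolic subgroup $P\cap N(Q)$ is therefore a product of infinite-index subgroups of $B_1$ and $B_2$, and $\chi_f$ vanishes on it by \eqref{eq:char}. Its Schreier graph in $N(Q)$ is a product of two infinite connected graphs, so it has one end. The function $f$ descends to this graph and is nonconstant on finitely many edges. This gives $f(Q)$. For the last claim, evaluate $f$ on large powers of an element of $N(Q)\cap N(Q')$ outside $P$.

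(2) Let $z=xux\inv$ be a basic element with domain $Q$. The hyperplanes dual to the line $x\langle u\rangle$ miss the convex subcomplex corresponding to $P$, since $z\notin P$. So $f=f(Q)$ on the halfspaces that they cut off far out at either end of the line. If $h$ is a height, choose $z$ with $\chi_h(z)\ne0$ and translate these halfspaces outward by powers of $z$. If $h$ is a wall, then $z\notin Q$, so $h$ is also constant on these halfspaces. Since $\lambda(h)\ne0$, we can choose $z$ so that its values at the two ends differ. Now apply Lemma~\ref{lem:dense}.

(3) This is the bounded packing argument of \cite{HW}. Assume $P$ is special. Let $D$ be a convex neighborhood of $P$ that contains $\delta f$, with $f=f(Q)$ on $Q\setminus D$. The cosets $q^nP$ are distinct, so a vertex lies in boundedly many of the sets $q^nD$. By the Helly property, some hyperplane separates $D$ from some $q^nD$ with $n>0$. Then $f=f(Q)$ on the side containing $q^n$, and $q^nf=f(Q)$ on the side containing $1$.
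\end{proof}

The halfspaces in the proof of (2) also show that for two walls with orthogonal domains, all four intersections of level sets are nonempty. Together with (2), this implies that \emph{two walls with the same level sets are equal}.

\begin{lemma}\label{lem:finite}
Let $\W$ be a finite union of $A$-orbits of cuts, and let $h$ be a cut with domain $Q$. The cuts in $\W$ that cross $h$ form finitely many $Q$-orbits.
\end{lemma}
\begin{proof}
Let $f$ have domain $P$. Enclose $\delta f$ and $\delta h$ in convex subcomplexes $D_f$ and $D_h$ on which $P$ and $Q$ act cocompactly. If $gD_f$ misses $D_h$, then $gf$ is constant on one side of a separating hyperplane and $h$ is constant on the other, so they are compatible. The remaining $g$ form finitely many double cosets $QgP$.
\end{proof}

\begin{lemma}\label{lem:corner}
Let $f$ and $h$ be functions with non-orthogonal domains $P$ and $Q$, and put $R=P\cap Q$. Let $\kappa\colon\R^2\to\R$ satisfy $\kappa(f(Q),\cdot)=0$ if $Q$ is visible from $P$, and $\kappa(\cdot,h(P))=0$ if $P$ is visible from $Q$. Then $k=\kappa(f,h)$ is an $R$-invariant $R$-function, and so takes finitely many values.

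If $P$ is visible from $Q$, then $K=\sum_{pR\subseteq P}pk$ has finitely many nonzero terms at each point. It is a $P$-invariant $P$-function, and it vanishes on $N(P)$ outside a neighborhood of $P$.
\end{lemma}
\begin{proof}
A basic element with domain $Q$ centralizes $R$ and is not in $P$. So $\chi_f$ vanishes on $R$, and by symmetry so does $\chi_h$. An edge of $\delta k\cap\delta f$ is near $P$. It is also near $Q$: either $P\subseteq Q$, or else $h=h(P)$ and $k=0$ at points near $P$ and far from $Q$. The same holds for $\delta k\cap\delta h$, so $\delta k$ is near $R$.

Suppose $P$ is visible from $Q$. In a neighborhood of $N(P)$, the support of $k$ is near $Q$. It is then near $P$ as well, because either $Q\subseteq P$ or $f=f(Q)$ at points near $Q$ and far from $P$. So this part of the support is near $R$, and the claims about $K$ follow.
\end{proof}

\section{Invariant systems}\label{sec:thin}

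In this section and the next, $G<\mathcal G$ is a finite subgroup and $\hG$ is its preimage in $\Aut(A)$.

\begin{proposition}\label{prop:exist}
The group $G$ fixes a system.
\end{proposition}

Heights with domain $A$ are compatible with everything, and the $G$-orbits of the exponent sums of the central vertices supply enough of them. By \eqref{eq:char}, all other cuts are invariant under the center, so they are cuts for the graph obtained by deleting the central vertices. We may therefore assume that $A$ is centerless, so that it has finite index in $\hG$. For the rest of this section, functions are integer-valued and are defined on $\hG$ instead of $A$. Extending the domain of definition makes no difference up to equivalence, and $\hG$ now acts by left translation.

Fix a finite presentation of $\hG$. For a $P$-function $f$ put
\[\|f\|_r=\sum_{|g|\le r}\ \sum_{Px\subseteq\hG}|f(xg)-f(x)|,\qquad \|f\|=(\|f\|_1,\|f\|_2,\dots).\]
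We order these sequences lexicographically. Call $f$ \emph{thin} if $\lambda(f)$ is not in the span of the classes of the $P$-functions of smaller norm. The set of thin functions is $\hG$-invariant.

\begin{lemma}\label{lem:thin}
The classes of the thin $P$-functions span $E_P$. Up to constants, the thin functions form finitely many $A$-orbits. A thin function with a link domain takes exactly two values, and they are consecutive.
\end{lemma}
\begin{proof}
Consider the equivalence relation on $\delta f$ generated by lying in a common $P$-orbit or on a common relator loop. The restriction of the coboundary of $f$ to an equivalence class is a cocycle, so it integrates to a $P$-function $f_j$. Then $f=\sum f_j$ up to a constant, and $\|f\|_1=\sum\|f_j\|_1$. Call $f$ \emph{connected} if there is only one class. Thin functions are connected.

If $f$ is connected and $\|f\|_1\le n$, then $\delta f$ has bounded diameter modulo $P$. If also $\lambda(f)\ne0$, then $f$ is nonconstant on $N(P)$, so $\delta f$ has an edge within bounded distance of $N(P)$. Hence there are finitely many such $f$ up to constants and the action of $N(P)$. Choose $n$ so large that their classes span $E_P$. Every thin function is among them. Induction on their finitely many norms shows that all their classes lie in the span of the thin classes.

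For a link domain, $f$ is $P$-invariant by \eqref{eq:char}, and hence bounded. Up to a constant it is the sum of the indicator functions of its superlevel sets, and the norms of these add up to $\|f\|$. If $f$ is thin, there can be only one.
\end{proof}

Let $f,h$ have non-orthogonal domains $P,Q$, and let $k$ be a $\{0,1\}$-valued function as in Lemma~\ref{lem:corner}. Define $D_f(k)$ to be the sequence whose $r$-th term is
\[\sum_{|g|\le r}\ \sum_{Rx\subseteq\hG}\Big(|(f-k)(xg)-(f-k)(x)|-|f(xg)-f(x)|\Big).\]
This is a finite sum. If $R=P$, then $D_f(k)=\|f-k\|-\|f\|$.

\begin{lemma}\label{lem:variation}
If $f$ is thin and $P$ is visible from $Q$, then $D_f(k)\ge0$.
\end{lemma}
\begin{proof}
Let $K$ be as in Lemma~\ref{lem:corner}, and for $j\ge0$ let $k_j$ be the indicator function of $K>j$. Then $\lambda(k_j)=0$, so $\|f-k_j\|\ge\|f\|$ by thinness. For an integer $n$ and $s\in\{0,\pm1\}$ we have $|n-s|-|n|=\theta_n(s)$, where $\theta_n(s)=-\mathrm{sgn}(n)s$ if $n\ne0$ and $\theta_0(s)=|s|$. The function $\theta_n$ is subadditive on $\R$, and it is additive on numbers of the same sign. Apply this to $\sum_jk_j=K=\sum pk$ on each pair $(x,xg)$. We get $\sum_j(\|f-k_j\|-\|f\|)\le D_f(k)$ in every coordinate.
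\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
By Lemma~\ref{lem:thin} it suffices to show that thin functions $f,h$ are compatible. Suppose they cross, and let $P,Q$ be their domains. We may replace either function by its negative, or add a constant to it.

Let $k$ be the indicator function of the \emph{corner} where $f>a$ and $h>b$, and assume that Lemma~\ref{lem:corner} applies to it. If this corner and the opposite corner, where $f\le a$ and $h\le b$, are both nonempty, then
\begin{equation}\label{eq:strict}
D_f(k)+D_h(k)<0.
\end{equation}
Indeed, suppose $k(x)=1$ and $k(y)=0$. Subtracting $k$ changes each of $|f(x)-f(y)|$ and $|h(x)-h(y)|$ by $\pm1$. At least one of them decreases, and both decrease if $y$ is in the opposite corner.

\emph{Case 1: neither domain contains the other.} Take $a=f(Q)$ and $b=h(P)$. Since $f$ and $h$ cross, we may choose signs so that $k\ne0$. The opposite corner is nonempty by Lemma~\ref{lem:position}(2). Both terms of \eqref{eq:strict} are nonnegative by Lemma~\ref{lem:variation}, a contradiction.

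\emph{Case 2: $P\subsetneq Q$.} Then $f$ is a wall, and we normalize it to take the values $0,1$ with $f(Q)=0$. The function $h$ is nonconstant on $\{f=1\}$. So for some $b$, both $k=f\cdot1_{h>b}$ and $f-k$ are nonzero $P$-functions. By thinness one of them has norm at least $\|f\|$. After changing the sign of $h$ we may assume it is $f-k$, so $D_f(k)\ge0$. Also $D_h(k)\ge0$ by Lemma~\ref{lem:variation}, and the opposite corner is nonempty by Lemma~\ref{lem:position}(2). This contradicts \eqref{eq:strict}.

\emph{Case 3: $P=Q$.} Both are walls, and we assume $\|f\|\le\|h\|$. By \eqref{eq:strict}, the norms of any two opposite corners have sum less than $\|f\|+\|h\|$. By thinness, each side of $h$ contains a corner of norm at least $\|h\|$. These two corners cannot be opposite, so together they form a side of $f$. The other side of $f$ contains a corner of norm at least $\|f\|$. It is opposite to one of the first two, a contradiction.
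\end{proof}

\section{Surgery}\label{sec:surgery}

\begin{theorem}\label{thm:poset}
In either setting, the fixed set $|\C|^G=|\C^G|$ is nonempty and contractible.
\end{theorem}

Fix $\Sigma_0\in\C^G$. For a cut $f$ with domain $P$, let $n(f)$ be the number of $P$-orbits of cuts in $\Sigma_0$ that cross $f$. It is finite by Lemma~\ref{lem:finite}. The theorem will follow from the next statement.

\begin{proposition}\label{prop:surgery}
Let $\W\supseteq\Sigma_0$ be a finite union of $\hG$-orbits of cuts, each orbit consisting of pairwise compatible cuts. Suppose $n$ is not identically zero on $\W$. Then there are a cut $f\in\W$ and finitely many \emph{new} cuts $f^*$, with the same domain as $f$, such that:
\begin{enumerate}[(a)]
\item $\lambda(f)$ lies in the span of the $\lambda(f^*)$;
\item every cut in $\W$ compatible with $f$ is compatible with each $f^*$;
\item $n(f^*)<n(f)$;
\item all $\hG$-translates of the new cuts are pairwise compatible.
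\end{enumerate}
\end{proposition}
\begin{proof}
Choose $h\in\Sigma_0$ that crosses some cut in $\W$, and let $Q$ be its domain.

\textbf{Choosing $f$.} Let $f\in\W$ cross $h$, and let $P$ be its domain. A \emph{pocket} of $f$ is a set $\{f\ne a\}$, where
\begin{itemize}
\item $a=f(Q)$, if $Q$ is visible from $P$;
\item $a$ is any value taken by $f$ on $\{h\ne h(P)\}$, if $Q\subsetneq P$;
\item $a$ is either value of the wall $f$, if $Q=P$.
\end{itemize}
By Lemmas~\ref{lem:finite} and~\ref{lem:corner}, the pockets form finitely many $Q$-orbits. An infinite descending chain of pockets would therefore give a pocket $\p$ of some $f$, and an element $q\in Q$, with $q\p\subsetneq\p$. This is impossible by \eqref{eq:char} if $q\in P$, and by Lemma~\ref{lem:position}(3) if $q\notin P$. So there is a minimal pocket $\p=\{f\ne a\}$. Among the cuts having this pocket, we take $f$ to be a height if possible.

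\textbf{Claim 1.} \emph{Let $f'\in\W$ have domain $P'\not\perp P$, with $f'\ne f$. If $\Omega=\{f=c\}\cup\{f'=a'\}$ and $c\ne a$, then $f'$ is compatible with $h$.}

Suppose $f'$ crosses $h$. We check that $\{f'\ne a'\}$ is a pocket.
\begin{itemize}
\item Suppose $Q$ is visible from both $P'$ and $P$. By Lemma~\ref{lem:position}(2) there is a point where $f=a$ and $f'=f'(Q)$, so $a'=f'(Q)$.
\item Suppose $Q$ is visible from $P'$ and $Q\subseteq P$. Then $P$ is visible from $P'$, and $a'=f'(P)=f'(Q)$ by parts (2) and (1) of the same lemma.
\item Suppose $Q\subsetneq P'$. Then $f'$ takes the value $a'$ on $\{h\ne h(P')\}$. Otherwise this set would lie in $\{f=c\}$, and $f$ would be compatible with $h$.
\item If $Q=P'$, then $a'$ is a value of $f'$ because $f$ is nonconstant.
\end{itemize}
Now $\{f'\ne a'\}\subseteq\{f=c\}\subseteq\p$, and minimality makes these equalities. So $f$ takes two values and is a wall. By our choice of $f$, the cut $f'$ is also a wall. It has the same level sets as $f$, so $f'=f$, a contradiction.

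\textbf{The new cuts.} If $f$ is a wall, let $S\le\hG$ be the stabilizer of $f$ and $\p$. If $f$ is a height, let $S=P$. The cuts $gh$ with $g\in S$ cross $f$, so they form finitely many $P$-orbits. When $P$ is visible from $Q$, put $\bb=\{h\ne h(P)\}$. There are three cases, and in each Lemma~\ref{lem:corner} shows that we obtain $P$-functions.

(i) \emph{$f$ is a wall and $P\subseteq Q$.} There are finitely many $gh$, since $P$ fixes each of them. Their common level sets divide $\p$ into finitely many parts. The new cuts are the indicator functions of the parts with nonzero class.

(ii) \emph{$f$ is a wall and $P\not\subseteq Q$.} Let $f^*$ be the indicator function of $\p\setminus\bigcup_{g\in S}g\bb$. By the last part of Lemma~\ref{lem:corner}, $\lambda(f^*)=\pm\lambda(f)$.

(iii) \emph{$f$ is a height.} With $R=P\cap Q$, put
\[f^*=f+\sum_{pR\subseteq P}p\big((a-f)1_\bb\big).\]
Then $\lambda(f^*)=\lambda(f)$. We claim that $f^*=a$ on $\bb$. It suffices to show that $\bb\cap p\bb=\emptyset$ for $p\in P\setminus Q$. The cuts $h$ and $ph$ lie in $\Sigma_0$, and their domains are not orthogonal by Lemma~\ref{lem:orth}. So $\Omega=\{h=b_1\}\cup\{ph=b_2\}$. Both functions equal $h(P)$ at some point, by Lemma~\ref{lem:position}(2), so some $b_i$ equals $h(P)$. If only one does, then $p\bb\subseteq\bb$ or $\bb\subseteq p\bb$, contrary to Lemma~\ref{lem:position}(3). So both do, and $\bb\cap p\bb=\emptyset$.

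In all cases (a) holds, and every new cut is compatible with $h$.

\textbf{Claim 2.} \emph{Let $f'$ be any cut with domain $P'\not\perp P$ and $\Omega=\{f=c\}\cup\{f'=a'\}$. Suppose $f'$ is compatible with $gh$ for each $g\in S$ with $\{f=c\}\subseteq g\p$. Then every new cut is constant on $\{f'\ne a'\}$, and hence is compatible with $f'$.}

The set $\{f'\ne a'\}$ lies in $\{f=c\}$, which is either contained in $g\p$ or disjoint from it. By the construction of the new cuts, it suffices to show in the first case that $gh$ is constant on $\{f'\ne a'\}$. After translating we may take $g=1$, so $c\ne a$.

Suppose $P'\perp Q$. A basic element with domain $Q$ then lies in $P'\setminus P$, and one with domain $P'$ lies in $Q\setminus P$. So both domains are visible from $P$, and Lemma~\ref{lem:position} gives $c=f(P')=f(Q)=a$, which is false. Therefore $\Omega=\{f'=a''\}\cup\{h=b\}$ for some $a''$ and $b$. If $a''\ne a'$, then $\{h\ne b\}\subseteq\{f=c\}$, although $f$ crosses $h$. So $a''=a'$, which proves the claim.

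\textbf{Conclusion.} If $f$ is a wall, each new cut is the indicator function of a subset of $\p$, so it is compatible with $f$. For any other cut in $\W$, Claim 1 and its $S$-translates supply the hypothesis of Claim 2. This proves (b). Since $\Sigma_0\subseteq\W$ and the new cuts do not cross $h$, we get (c).

For (d), let $f_1^*,f_2^*$ be new cuts and $\gamma\in\hG$. We may assume that the domains of $f$ and $\gamma f$ are not orthogonal. If $\gamma f=f$, then $f$ is a wall and $\gamma$ either lies in $S$ or swaps the two sides of $f$. In both cases $f_1^*$ and $\gamma f_2^*$ are indicator functions of equal or disjoint sets.

Otherwise write $\Omega=\{f=c\}\cup\{\gamma f=a'\}$. Claims 1 and 2, translated by $\gamma$, show that $\gamma f_2^*$ is constant on $\{f\ne c\}$. So $\Omega=\{f=c\}\cup\{\gamma f_2^*=a^*\}$ for some $a^*$. If $g\in S$ and $\{f=c\}\subseteq g\p$, then $gh$ is compatible with $\gamma f$ by Claim 1, and hence with $\gamma f_2^*$ by (b). Now Claim 2 applies to $f'=\gamma f_2^*$.
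\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poset}]
Let $\C^G(\W)$ be the poset of invariant systems contained in $\W$. Every finite subcomplex of $|\C^G|$ lies in some $|\C^G(\W)|$, with $\W$ a finite union of invariant systems including $\Sigma_0$. We show that the inclusion $\C^G(\W)\to\C^G$ is null-homotopic, using the fact that comparable poset maps are homotopic.

If $n$ vanishes on $\W$, use $\Sigma\subseteq\Sigma\cup\Sigma_0\supseteq\Sigma_0$. Otherwise apply Proposition~\ref{prop:surgery}. Let $O$ be the orbit of $f$, and let $O^*$ be the union of the orbits of the new cuts. Put $\Sigma^+=\Sigma\cup O^*$ if $O\subseteq\Sigma$, and $\Sigma^+=\Sigma$ otherwise. By (a), (b) and (d), the poset maps
\[\Sigma\subseteq\Sigma^+\supseteq\Sigma^+\setminus O\]
deform the inclusion into $\C^G((\W\setminus O)\cup O^*)$. By (c), one orbit has been replaced by finitely many orbits with smaller values of $n$. Such a process terminates.
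\end{proof}

\section{Systems and $\G$-complexes}\label{sec:K}

In this section we work in the untwisted setting. The halfspaces of $\US$ define walls, and we write $\Sigma_\Sa$ for the set of them. For $s\in V^\pm$, let $\hh_s$ be the halfspace containing $s$ but not $1$. If $L$ is the link of a vertex, the $A_L$-translates of the $\hh_s$ with $s\notin L^\pm$ cover $A\setminus A_L$. Two of them are equal, disjoint, or bounded by crossing hyperplanes.

A $\G$-partition $\WP$ with link $L$ therefore defines an $A_L$-invariant wall $f_\WP$, whose value on $\hh_s$ records the side containing $s\inv$. Its class is $\pm1$ on the bases of $\WP$, and $0$ on the other vertices with link $L$. By the construction of blowups, the translates of $f_\WP$ are the walls defined by the lifts of the hyperplane $\WP$.

\begin{lemma}\label{lem:partition}
The walls that are compatible with $\Sigma_\Sa$ but do not belong to it are exactly the translates $xf_\WP$. Such a wall determines $\WP$ and the coset $xA_L$. Distinct hyperplanes of $\US$ define distinct walls.
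\end{lemma}
\begin{proof}
By Lemma~\ref{lem:orth}, the hyperplanes whose domains are not orthogonal to $A_L$ are those missing $A_L$. The wall $f_\WP$ is constant on the side of such a hyperplane away from $A_L$. It is nonconstant on the other side, which contains the complement of a translate of some $\hh_s$, because each side of $\WP$ has a letter other than $s$. So $f_\WP$ is compatible with $\Sigma_\Sa$, is not in $\Sigma_\Sa$, and determines the coset $A_L$ and the partition $\WP$. The same argument applies to the wall bounding $\hh_v$ and any $s\ne v$, since $v$ is not central. This gives the last statement.

Conversely, let $f\notin\Sigma_\Sa$ be a wall compatible with $\Sigma_\Sa$, with domain $A_L$. For each hyperplane missing $A_L$, the boundary values of $f$ are constant on exactly one side. Call the other side \emph{large}. Any two large halfspaces meet.

A large halfspace missing $A_L$ meets $\delta f$, so it lies within some fixed distance $r$ of $A_L$. There are at most $(r+1)\dim\Sa$ of these, since any finite number of them share a vertex, and those at equal distance from $A_L$ are bounded by crossing hyperplanes. Let $x$ be the vertex of their intersection nearest to $1$. By the Helly property, $x$ lies in every large halfspace. So does every point of $A_Lx$. Hence only hyperplanes crossing $A_L$ separate points of $A_Lx$, and $x$ normalizes $A_L$.

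After translating by $x\inv$, the boundary values of $f$ are constant on each $\hh_s$ with $s\notin L^\pm$. This divides the letters into two sides. Commuting letters that are not mutually inverse lie on the same side, by Lemma~\ref{lem:dense}. There is a base because $\lambda(f)\ne0$. Neither side is a single letter because $f\notin\Sigma_\Sa$.
\end{proof}

\begin{proposition}\label{prop:K}
Sending a marked $\G$-complex to the set of walls defined by the hyperplanes of its universal cover gives a $U(A)$-equivariant isomorphism $K_\G\cong|\C|$. Two hyperplanes of the universal cover cross if and only if their domains are orthogonal.
\end{proposition}
\begin{proof}
By equivariance it suffices to consider $\Sa^\Pi$ with its standard marking. Crossing hyperplanes have orthogonal domains by (B1). Conversely, walls with orthogonal domains have four nonempty corners, so their hyperplanes cross. Disjoint hyperplanes give compatible walls, so we obtain a system.

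By Lemma~\ref{lem:partition}, distinct hyperplanes give distinct walls. Hence the halfspaces of the universal cover form the same poset as the corresponding subsets of $\Omega$. A finite-dimensional CAT(0) cube complex is recovered from its poset of halfspaces \cite{Rol,Sag}. So the system determines the marked complex, and inclusions of systems correspond to collapses.

It remains to prove surjectivity. If $\WP$ and $\WP'$ are incompatible partitions, then each side of one shares a letter with each side of the other, so $f_\WP$ crosses $f_{\WP'}$. By Lemma~\ref{lem:partition}, every system containing $\Sigma_\Sa$ thus comes from a blowup. It therefore suffices to show that each minimal system is a $U(A)$-translate of $\Sigma_\Sa$.

The minimal systems are those whose orbits give a basis of each $E_{P_v}$. Any two minimal subsystems of a given system are connected by exchanging one orbit at a time. A single exchange in $\Sigma_\Sa$ replaces the orbit of a hyperplane $v$ by the orbit of some $f_\WP$ with base $v$. By (B2) the result is a translate of $\Sigma_\Sa$. So if one minimal subsystem of a system is a translate of $\Sigma_\Sa$, then all of them are. Since $|\C|$ is connected by Theorem~\ref{thm:poset}, we are done.
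\end{proof}

Combining this with Theorem~\ref{thm:poset} gives our result on $K_\G$.

\begin{theorem}\label{thm:untwisted}
For every finite subgroup $G<U(\AG)$, the fixed set $K_\G^G$ is nonempty and contractible. Thus $K_\G$ is a cocompact model for $\underline EU(\AG)$. \qed
\end{theorem}

\section{Coordinates on $\OG$}\label{sec:O}

From now on we work in the twisted setting. A $\G$-complex is the product of a standard torus, for the central vertices, with a complex to which Section~\ref{sec:K} applies.

\subsection{Metric systems}
\begin{definition}
A \emph{metric system} $m$ consists of the following $A$-equivariant data:
\begin{itemize}
\item finitely many orbits of walls, each with a positive \emph{weight}, whose classes span $E_P$ for every link domain $P$;
\item for each star domain $P$, an inner product $q_P$ on $E_P$, and a linear section $s_P$ of $\lambda$ from $E_P$ to the space of equivalence classes of $P$-functions.
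\end{itemize}
The \emph{cuts of $m$} are its walls and the heights $s_P(e)$ with $e\ne0$. We require them to be pairwise compatible. Two metric systems are \emph{compatible} if each cut of one is compatible with each cut of the other.
\end{definition}

Let $P$ be a star domain and let $h$ be a cut whose domain is not orthogonal to $P$. By Lemma~\ref{lem:position}(2), a height $f$ with domain $P$ is compatible with $h$ if and only if
\begin{equation}\label{eq:linear}
f\text{ is constant on }\{h\ne h(P)\}.
\end{equation}
This condition is linear in $f$. Consequently, \emph{convex combinations of pairwise compatible metric systems are metric systems}.

Fix finitely many orbits of walls and, equivariantly, a finite-dimensional space of classes of $P$-functions for each star domain $P$. The metric systems using only these form a \emph{piece}. We regard a piece as a subset of a finite-dimensional vector space, giving absent walls weight zero. It is locally closed, because compatibility is a closed condition while spanning and positive definiteness are open.

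\subsection{The metric system of a skewed complex}
Let $Y$ be the universal cover of a $\G$-complex with an untwisted marking, with its hyperplanes oriented equivariantly. We regard functions on $Y$ as functions on $A$ by means of an orbit map. For a hyperplane $H$, let $x_H\colon Y\to[0,1]$ be the coordinate across its carrier, extended to be locally constant elsewhere. If $H$ has stabilizer $xA_{\lk(u)}x\inv$, we give it the domain $xP_ux\inv$, and we call it twist-minimal or twist-dominant according to the type of $u$.

Let $z=xvx\inv$ with $v$ twist-dominant. The hyperplanes with stabilizer $xA_{\lk(v)}x\inv$ form a bi-infinite \emph{chain}, which is translated by $z$. By Proposition~\ref{prop:K}, two hyperplanes cross if and only if their domains are orthogonal and they are not in the same chain.

A domain $Q$ is \emph{subordinate} to a star domain $P$ if $N(Q)\subseteq P$. The domains subordinate to $P_v$ are the $P_v$-conjugates of the $P_u$ with $u\le_tv$, and each domain is subordinate to only finitely many others. A \emph{$P$-combination} is a sum $\sum c_Hx_H$ over the hyperplanes with domain subordinate to $P$, with coefficients constant on $P$-orbits. Like a transfer, it is a $P$-function defined up to a constant.

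\begin{lemma}\label{lem:PL}
Let $F\neq F'$ be functions on $Y$ with non-orthogonal domains $P,P'$. Suppose each is either a combination or of the form $x_H$ with $H$ twist-minimal. Then $Y$ is the union of a level set of $F$ and a level set of $F'$.
\end{lemma}
\begin{proof}
Let $\mathcal H$ and $\mathcal H'$ be the sets of hyperplanes allowed to occur in $F$ and $F'$. The union of the hyperplanes in $\mathcal H$ is connected. Indeed, if $P=P_v$ is a star domain, then $\mathcal H$ contains hyperplanes outside the chain of $v$, and each of these crosses the whole chain. No member of $\mathcal H$ meets a member of $\mathcal H'$, for otherwise Lemma~\ref{lem:orth} would give $P\perp P'$.

So each $H\in\mathcal H$ has a side containing all of $\mathcal H'$. Let $a_H\in\{0,1\}$ be the value of $x_H$ on that side, and define $a_{H'}$ symmetrically. At any point of $Y$, and for any $H\in\mathcal H$ and $H'\in\mathcal H'$, we have $x_H=a_H$ or $x_{H'}=a_{H'}$. Hence either all the first equations hold or all the second ones do.
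\end{proof}

Suppose the twist-dominant hyperplanes are given $A$-invariant positive numbers $\ell_H$, summing to $1$ over a period of each chain. Put $\xi_z=\sum\ell_Hx_H$, summed over the chain of $z$. For a vertex $v$, the function $\xi_v$ is a height whose character is the exponent sum $v^*$. We call the $\xi_z$ and the twist-minimal $x_H$ the \emph{cubical coordinates}.

\begin{lemma}\label{lem:orthogonal}
The allowable structures are exactly the $A$-invariant metrics
\begin{equation}\label{eq:metric}
ds^2=\sum_{H\text{ twist-minimal}}t_H^2\,dx_H^2+\sum_{P\text{ star domain}}\ \sum_i dF_{P,i}^2
\end{equation}
in which $t_H>0$, the $F_{P,i}$ are $P$-combinations that are linear in the cubical coordinates for some choice of the $\ell_H$, and the $\lambda(F_{P,i})$ form a basis of $E_P$. The structure determines the $t_H$, and determines the $F_{P,i}$ up to constants and orthogonal changes of basis.
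\end{lemma}
\begin{proof}
Use the notation of (A1). By maximality, a cube with an edge based at $u$ has an edge based at every $w\ge_tu$. For each $\le_t$-equivalence class $I$ of edges, let $W_I$ be the orthogonal complement in $K_I$ of the span of the strictly larger edges. Condition (A1) holds if and only if the $W_I$ are pairwise perpendicular. In that case $ds^2=\sum_I|\pi_I|^2$, where $\pi_I$ is the orthogonal projection to $W_I$, and $\pi_I(e_j)=0$ unless $e_j\le_tI$.

Take $\ell_H$ proportional to the length of the edges dual to $H$. For $e_j\le_tI$, the vector $\pi_I(e_j)$ is determined by the inner products among $e_j$ and the twist-dominant directions above it. Inner products are unchanged on passing to a parallel square. So by (A2), $\pi_I(e_j)$ depends only on the hyperplane dual to $e_j$, and along a chain it is proportional to $\ell_H$.

A twist-minimal class $I$ thus contributes $t_H^2dx_H^2$. For a twist-dominant class with domain $P$, the components of $\pi_I$ in an orthonormal basis are the differentials $dF_{P,i}$. Conversely, on each maximal cube the forms in \eqref{eq:metric} are block triangular in the $dx_H$, with invertible diagonal blocks. They therefore define a parallelotope, and (A1) and (A2) hold.
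\end{proof}

We call the twist-minimal $x_H$ and the $F_{P,i}$ the \emph{metric coordinates}. For $\tau\in\TG$, define $\mu(\tau)$ as follows. Its walls are the twist-minimal hyperplanes, with weights $t_H$. The section $s_P$ sends $\lambda(F_{P,i})$ to $F_{P,i}$, and $q_P$ makes these classes orthonormal. By Lemma~\ref{lem:PL} this is a metric system. The map $\mu$ is $U(A)$-equivariant, so we may extend it equivariantly to skewed complexes with arbitrary markings.

\begin{lemma}\label{lem:realize}
Every metric system $m$ is $\mu(\tau(m))$ for some $\tau(m)\in\TG$. For $m$ close to $m_0$ in a given piece, the choices can be made so that $\tau(m)$ collapses to $\tau(m_0)$ by uniformly Lipschitz maps, and $\tau(m)\to\tau(m_0)$ as $m\to m_0$.
\end{lemma}
\begin{proof}
We construct heights $\xi_v$ with character $v^*$, by induction along $\le_t$. By \eqref{eq:char}, the character of any $P_v$-function is supported on $\{u\mid u\le_tv\}$. For each class $[u]$ with $u<_tv$, choose cuts whose classes form a basis of $E_{P_u}$. Use walls of $m$ if $u$ is twist-minimal, and the heights $\xi_{u'}$ with $u'\in[u]$ otherwise.

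By Lemma~\ref{lem:transfer}, the characters of the transfers of these cuts to $P_v$ are block triangular with respect to $\le$. They form a basis for the span of the $u^*$ with $u<_tv$. So a unique linear combination of these transfers can be subtracted from $s_{P_v}(v^*)$ to leave a height $\xi_v$ with character $v^*$. We extend this definition equivariantly to the conjugates of $v$.

Any cut $h$ compatible with all cuts of $m$ is compatible with $\xi_v$. To see this, let $h$ have domain $P'\not\perp P_v$, and let $Q$ be subordinate to $P_v$. Lemma~\ref{lem:orth} shows that $Q\not\perp P'$ and $v\in Q\setminus P'$. So $Q$ is visible from $P'$, and $h(Q)=h(P_v)$. By induction, every term in the transfers above is constant on $\{h\ne h(P_v)\}$, and \eqref{eq:linear} applies. Taking $h$ to be first a cut of $m$ and then one of the $\xi_z$, we see that all these cuts are pairwise compatible.

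The values of $\xi_v$ on $\Omega$ form finitely many classes modulo $1$. If $v$ is not central, each gap between consecutive values gives a wall $\{\xi_v>t\}$ of the untwisted setting, with domain $A_{\lk(v)}$. These walls, their translates and the walls of $m$ form an untwisted system for $A$ modulo its center. Let $X$ be the product of the complex given by Proposition~\ref{prop:K} with the central torus. If the $\ell_H$ are the lengths of the gaps, then the cubical coordinates of $X$ represent the $\xi_z$ and the walls of $m$. Each $s_P(e)$ is then represented by a $P$-combination that is linear in these coordinates, and Lemma~\ref{lem:orthogonal} gives $\tau(m)$.

For $m$ close to $m_0$, use the same walls of $m_0$ in all the transfers. Then $\xi_v$ varies continuously in a finite-dimensional space. So there is a fixed partition of $\Omega$, with finitely many $P_v$-orbits of parts, on whose parts $\xi_v$ is constant. The gaps for $m_0$ therefore persist, and $\tau(m)$ collapses to $\tau(m_0)$. The additional hyperplanes have $t_H\to0$ or $\ell_H\to0$, and the additional twist-minimal ones do not occur in any $F_{P,i}$. So their dual edges shrink to zero, while all other lengths and angles converge. The collapse map is given by the $x_H$ of the surviving hyperplanes, and these have bounded gradients.
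\end{proof}

\begin{lemma}\label{lem:same}
Two skewed $\G$-complexes with arbitrary markings define the same point of $\OG$ if and only if they have the same metric system.
\end{lemma}
\begin{proof}
Let $Y$ and $Y'$ be the universal covers, with base points $p_0$ and $p_0'$.

\textbf{Suppose the metric systems agree.} Match the metric coordinates $F_i$ of $Y$ with those $F_i'$ of $Y'$ so that corresponding functions have the same boundary values. (For the domain $A$, match the characters and choose the constants arbitrarily.) By Lemma~\ref{lem:dense}, $F_i(p_0)=F'_i(p_0')$ for all but finitely many $i$.

Inverting the triangular change of coordinates, we can write each cubical coordinate $y$ of $Y'$ as $y(p_0')+\sum c_i(F_i'-F_i'(p_0'))$. Define a function on $Y$ by
\[\hat y=y(p_0')+\sum c_i\big(F_i-F_i'(p_0')\big).\]
It is a twist-minimal $x_H$ or a combination, with the same domain and boundary values as $y$. Each $F_i'$ occurs in finitely many $y$. So at each point of $Y$ we have $\hat y=y(p_0')$ for all but finitely many $y$.

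Lemma~\ref{lem:PL} gives a relation ``$y_1=a_1$ or $y_2=a_2$'' on $Y'$ for each pair of distinct cubical coordinates with non-orthogonal domains. It gives a similar relation for $\hat y_1,\hat y_2$ on $Y$. The constants are the same, since they are determined by boundary values (Lemma~\ref{lem:position}(2) and, for two walls with the same domain, their nesting). The points of $Y'$ are exactly the families of values of the cubical coordinates that satisfy these relations and differ from the values at $p_0'$ in finitely many places. This is the usual description of a CAT(0) cube complex by its hyperplanes, with each chain grouped together.

So there is a map $\Phi\colon Y\to Y'$ with $y\circ\Phi=\hat y$, and hence $F_i'\circ\Phi=F_i$. The metric coordinates separate points, so $\Phi$ is equivariant, and the symmetric construction gives its inverse. It is piecewise linear and preserves \eqref{eq:metric}, so it is an isometry.

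\textbf{Suppose $Y=Y'$ as metric $A$-spaces.} We first recover the $F_{P,i}$ from the metric and the action. This is a statement about one complex, so we may assume its marking is untwisted. Let $P=P_v$ be a star domain, and let $M$ be the union of the carriers in the chain of $v$. It contains the carrier of every hyperplane with domain subordinate to $P$, so the $F_{P,i}$ are locally constant outside $M$.

For $w\ge_tv$, the chain of $w$ crosses all other hyperplanes meeting $M$. So $M$ is combinatorially a product $M_0\times\R^n$, with coordinates $\xi_w$ on $\R^n$. Let $F\colon Y\to\R^n$ collect the metric coordinates whose domains contain $P$. No other metric coordinate involves these $\xi_w$. Using $F$ in their place therefore makes $M$ a metric product $M_0\times\R^n$, and $C(P)$ acts on it as a lattice of translations of the second factor.

Since $F$ is $1$-Lipschitz, $M\subseteq\Min(C(P))$. Conversely, if $p\in\Min(v)$, then $F$ embeds the geodesic from $p$ to $vp$ isometrically. Some $F_{P,i}$ is strictly monotone along it, so $p\in M$. Thus $M=\Min(C(P))$, and its splitting is the one given by the flat torus theorem. On $M$, the $F_{P,i}$ form an orthonormal basis of the linear functions on $\R^n$ that are invariant under the centralizers of all domains properly containing $P$. Each $F_{P,i}$ is constant on the geodesic from any point to its projection on $M$. This determines the $F_{P,i}$, and hence $s_P$ and $q_P$.

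It remains to show that the twist-minimal hyperplanes and their weights agree. This is essentially contained in \cite[Section 7]{BCV}, but we give a proof. The carrier of a twist-minimal hyperplane $H$ is a metric product with an interval of length $t_H$, by the same change of coordinates as above. So for $0<r<1$, the slice $H_r=\{x_H=r\}$ and its two sides are convex.

Slices have no free faces. Indeed, each side of a hyperplane $J$ contains a hyperplane crossing everything that $J$ crosses, for instance a translate of $J$ under the normalizer of its stabilizer. The carrier of a nearest such hyperplane contains the whole boundary of the carrier of $J$ on that side. Hence geodesics in $H_r$ extend \cite[II.5.10]{BH}, and bounded convex functions on $H_r$ are constant.

Let $P$ be the domain of $H$. Choose $p\in H_r$ in the interior of a maximal cube of each structure, which is possible for a dense set of $r$. By maximality, the $Y'$-cube at $p$ is dual to a hyperplane $J$ whose domain is not orthogonal to $P$. The two cubes at $p$ have the same star domains, since these are detected by the $F_{Q,i}$. So $J$ is twist-minimal.

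Take a hyperplane $H'\ne J$ of $Y'$ with domain $P$. It is disjoint from $J$, so we may orient $J$ with $x_J=0$ on $H'$. Both $H_r$ and $H'$ are $P$-cocompact. The distance to each set $\{x_J\le r'\}$ with $0<r'<1$ is therefore bounded and convex on $H_r$, hence constant. Thus $H_r$ lies in a slice of $J$. By symmetry that slice lies in a slice of a hyperplane of $Y$, which can only be $H$. So the two slices are equal, and $H$ and $J$ define the same wall. This determines $J$ independently of $r$. Hence the carriers of $H$ and $J$ coincide, and $t_H=t_J$.
\end{proof}

\begin{proposition}\label{prop:O}
The map $\mu$ induces an $\Out(A)$-equivariant bijection from $\OG$ to the set of metric systems. Its inverse is continuous on each piece. Each point $x\in\OG$ has a neighborhood that maps continuously into a piece and consists of points compatible with $x$. The space $\OG$ is locally compact, second countable and metrizable, and the action on it is proper.
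\end{proposition}
\begin{proof}
Lemmas~\ref{lem:realize} and~\ref{lem:same} give the bijection. Since $\Theta$ is continuous, they also give the continuity of its inverse on pieces.

Let $\sigma$ be a continuous section of $\Theta$. Let $U_x$ be the preimage under $\sigma$ of the open star of the cell containing $\sigma(x)$. For $x'\in U_x$, the complex $\sigma(x')$ is one of finitely many that collapse to $\sigma(x)$. The cuts of both $x$ and $x'$ are represented by hyperplanes and combinations on this complex. So they lie in a fixed piece, and they are compatible by Lemma~\ref{lem:PL}. The weight $t_H$ and the coefficients of $x_H$ in the $F_{P,i}$ are continuous functions of lengths and angles, and they are bounded by the length of the edge dual to $H$. Hence $\mu\circ\sigma$ is continuous on $U_x$.

It follows that $U_x$ is homeomorphic to an open subset of a piece, and there are countably many such sets. Weights, inner products and differences of boundary values (or characters, for the domain $A$) are continuous functions separating the points of $\OG$. So $\OG$ is Hausdorff, locally compact and second countable, and therefore metrizable.

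By Lemma~\ref{lem:realize}, each point has a neighborhood in which the markings are represented by uniformly Lipschitz maps to $\Sa$, and the generators by based loops of bounded length. Suppose $\phi\in\Out(A)$ takes a point of one such neighborhood into another. Then $\phi$ has a representative sending the generators to words of bounded length. There are finitely many such $\phi$.
\end{proof}

\section{Fixed sets in $\OG$}\label{sec:main}

We now identify $\OG$ with the set of metric systems.

\begin{theorem}\label{thm:main}
For every finite subgroup $G<\Out(\AG)$, the fixed set $\OG^G$ is nonempty and contractible. The action of $\Out(\AG)$ on $\OG$ is proper, and $\OG$ is equivariantly homotopy equivalent to a simplicial model for $\underline E\Out(\AG)$.
\end{theorem}
\begin{proof}
We compare $\OG$ with $|\C|$. A system $\Sigma$ determines a metric system $m(\Sigma)$ as follows. Give each wall weight $1$. Let $f_1,\dots,f_n$ be the heights with a given domain $P$. The map $\R^n\to E_P$ sending $c$ to $\sum c_j\lambda(f_j)$ restricts to an isomorphism on the orthogonal complement of its kernel. This isomorphism defines $q_P$, and following its inverse by $c\mapsto\sum c_jf_j$ defines $s_P$. Extending linearly over simplices gives a continuous equivariant map $\beta\colon|\C|\to\OG$.

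Conversely, a point $x\in\OG$ determines a system $\Sigma(x)$. It consists of the walls of $x$ and the heights $s_P(e)$, where $e$ runs over the nonzero lattice points in the smallest closed $q_P$-ball about $0$ whose lattice points span $E_P$.

By Proposition~\ref{prop:O}, the action is proper and $\OG$ is locally compact, $\sigma$-compact and metrizable. So $\OG$ has an invariant metric \cite[Chapter I]{Kos}. Choose an invariant, locally finite cover by balls $B(x_i,r_i)$, so small that all points of $B(x_i,2r_i)$ are compatible with $x_i$. If two of these balls meet, their centers are compatible. So if $x$ lies in the balls with indices in a set $I$, then $\bigcup_{i\in I}\Sigma(x_i)$ is a system, and its cuts are compatible with those of $x$.

Normalizing the functions $\max(0,r_i-d(\cdot,x_i))$ gives an equivariant map from $\OG$ to the nerve of the cover. The assignment $I\mapsto\bigcup_{i\in I}\Sigma(x_i)$ maps the barycentric subdivision of the nerve to $|\C|$. Let $\alpha\colon\OG\to|\C|$ be the composition. By \eqref{eq:linear}, $\beta\alpha(x)$ is compatible with $x$. Hence
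\[(x,t)\longmapsto(1-t)x+t\,\beta\alpha(x)\]
is an equivariant homotopy from the identity to $\beta\alpha$. Locally it is a continuous map into a piece, so it is continuous by Proposition~\ref{prop:O}.

Thus $\OG^G$ is a homotopy retract of $|\C|^G$, which is nonempty and contractible by Theorem~\ref{thm:poset}. Stabilizers in $|\C|$ are finite because $\beta$ is equivariant, so $|\C|$ is a model for $\underline E\Out(A)$. By the universal property of this model, $\alpha\beta$ is equivariantly homotopic to the identity.
\end{proof}

An inner product on $\R^k$ is \emph{well-rounded} if the shortest nonzero vectors of $\Z^k$ have length $1$ and span $\R^k$. Ash \cite{Ash} proved that the well-rounded inner products form a $\GL(k,\Z)$-equivariant deformation retract of the space of all inner products, with compact quotient.

\begin{theorem}\label{thm:spine}
The space $\OG$ has an $\Out(\AG)$-equivariant deformation retract with compact quotient.
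\end{theorem}
\begin{proof}
Let $\mathcal R$ be the set of metric systems in which every $q_P$ is well-rounded, all weights are at most $1$, and the walls of weight $1$ span $E_P$ for each link domain $P$. To retract onto $\mathcal R$, leave the $s_P$ alone and apply Ash's deformation to the $q_P$. If there are link domains, let $\theta$ be the largest number such that the walls of weight at least $\theta$ span at all of them, and move each weight $t$ linearly to $\min(t/\theta,1)$. This deformation is equivariant and is continuous on pieces.

We now move an arbitrary $m\in\mathcal R$ into a fixed compact set. For $v$ twist-dominant, $C(P_v)$ is a lattice in a Euclidean space, as in the proof of Lemma~\ref{lem:same}. The inner product on its quotient by $\langle w\mid w>_tv\rangle$ is dual to $q_{P_v}$. Work downward along $\le_t$. First change the basis $[v]$ so that the matrix of $q_{P_v}$ lies in a fixed compact set. Then use twists to reduce the elements of $[v]$ modulo the lattice $\langle w\mid w>_tv\rangle$, whose generators are already bounded. After this, all twist-dominant vertices have uniformly bounded translation length.

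Realize the resulting point by a skewed complex $(X,\F)$ with an untwisted marking. Applying an element of $U(A)$, we may assume that $X$ is one of the finitely many blowups, with its standard marking. Elements of $U(A)$ only permute and invert the conjugacy classes of the twist-dominant vertices, so the bounds persist. In particular, the twist-dominant edges have bounded length.

Let $H$ be a twist-minimal hyperplane of $X$ with base $u$. Its dual edge, viewed as a vector, is at distance $t_H\le1$ from the span of the translation vectors of the vertices $w>_tu$. The carrier of $H$ is invariant under the flow along the axes of such a $w$. The Dehn twist along this flow is a homeomorphism of $X$ supported in the carrier. It pulls $\F$ back to the allowable structure in which the translation vector of $w$ has been added to the edges dual to $H$, and no other edge has changed. So, staying in the same $\Out(A)$-orbit, we can bound the lengths of all edges.

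The coefficients of the $F_{P,i}$ are now bounded. Our point therefore lies in a bounded subset of one of finitely many pieces, with each $q_P$ in a fixed compact set and with a spanning set of walls of weight $1$. The points of $\mathcal R$ satisfying these conditions form a compact set.
\end{proof}

\begin{corollary}\label{cor:finite}
The group $\Out(\AG)$ has finitely many conjugacy classes of finite subgroups.
\end{corollary}
\begin{proof}
Let $D$ be a compact set whose translates cover $\mathcal R$. By Theorems~\ref{thm:main} and~\ref{thm:spine}, every finite subgroup has a conjugate that fixes a point of $D$. This conjugate lies in $\{\phi\mid\phi D\cap D\ne\emptyset\}$, which is finite because the action is proper.
\end{proof}

\end{document}
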